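\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Metric conformality and smoothness\\ in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Liouville's theorem for all equiregular sub-Riemannian manifolds: a homeomorphism that satisfies the metric definition of quasiconformality with constant $1$, outside the usual exceptional sets, is a smooth conformal diffeomorphism. In this generality the statement was known conditionally on a regularity theory for the subelliptic $Q$-Laplacian, which our proof does not use. As an application, a compact equiregular manifold with noncompact conformal group is the boundary sphere of a rank one symmetric space. In a space whose dimension varies from point to point, the theorem can fail, and even Lipschitz continuity can be lost.
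\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Y$ be a homeomorphism of metric spaces. Its distortion at a point $x$ and a scale $r>0$ is measured by comparing
\[
L_f(x,r):=\sup_{d(y,x)\le r}d(f(y),f(x))
\qquad\text{with}\qquad
l_f(x,r):=\inf_{d(y,x)\ge r}d(f(y),f(x)).
\]
The upper and lower linear dilatations are
\[
H_f(x):=\limsup_{r\to0}\frac{L_f(x,r)}{l_f(x,r)},
\qquad
h_f(x):=\liminf_{r\to0}\frac{L_f(x,r)}{l_f(x,r)}.
\]

Bounds on these metric quantities force analytic regularity. In $\R^n$ they give absolute continuity on almost every line, by Gehring \cite{Ge}. Margulis--Mostow \cite{MM} treated Carnot--Carath\'eodory spaces, and Ahlfors regular spaces were treated by Heinonen--Koskela \cite{HK}, Balogh--Koskela--Rogovin \cite{BKR} and Williams \cite{Wi}. Lahti--Zhou \cite{LZ} obtained Sobolev regularity even when the dimension changes from point to point. For recent work on the admissible exceptional sets, see \cite{EKN,Nt}.

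In Gehring's paper, absolute continuity is the first step toward a much stronger conclusion, \emph{Liouville's theorem}: if $H_f\equiv1$, then $f$ is smooth and conformal. See also Reshetnyak \cite{Re}. Lelong-Ferrand \cite{Fe76} extended this to Riemannian manifolds, Capogna \cite{Ca} to Heisenberg groups, and Capogna--Cowling \cite{CC} to all Carnot groups. Capogna--Le Donne \cite{CL} proved that isometries of equiregular sub-Riemannian manifolds are smooth.

For conformal maps of these manifolds, the closest earlier work is that of Capogna--Citti--Le Donne--Ottazzi \cite{CCLO}. They proved Liouville's theorem under the hypothesis that $Q$-harmonic functions have H\"older continuous horizontal gradients and square integrable second horizontal derivatives, and they verified the hypothesis for contact manifolds. Building on Zhong \cite{Zh}, Citti--Mukherjee \cite{CM} proved H\"older continuity of the gradient for vector fields of step two. As far as we know, the hypothesis remains open in general step.

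We prove the theorem unconditionally. Here is our main result.

\begin{theorem}\label{thm:intro}
Let $M$ and $N$ be equiregular sub-Riemannian manifolds, both of Hausdorff dimension $Q\ge2$, and let $f\colon M\to N$ be a homeomorphism such that
\begin{itemize}
\item[(1)] $h_f<\infty$ outside a set of $\sigma$-finite $\mathcal H^{Q-1}$-measure;
\item[(2)] $h_f=1$ almost everywhere.
\end{itemize}
Then $f$ is a $C^\infty$ diffeomorphism, and it is conformal: at every point, $df$ maps the horizontal space onto the horizontal space by a similarity.
\end{theorem}

\begin{remark}
There is no restriction on the step, and the tangent group may vary from point to point. Conditions (1) and (2) are those of \cite[Theorem 1.1]{BKR} with dilatation bound $1$. They hold in particular when $H_f\equiv1$.
\end{remark}

\begin{remark}
Equiregular manifolds are locally Ahlfors regular. By \cite{LZ}, this property can largely be dispensed with when only Sobolev regularity is sought. For smoothness the situation is different. Example \ref{ex:singular} gives a smooth Carnot--Carath\'eodory structure with a single singular point, and a homeomorphism with $H_f\equiv1$ that is not locally Lipschitz. The horizontal distribution in that example drops rank. We do not decide whether Theorem \ref{thm:intro} extends to non-equiregular distributions of constant rank.
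\end{remark}

As in \cite{Re,CC,CCLO}, we use the fact that the components of $f$ solve an equation of $Q$-Laplace type. The difficulty with this equation is its degeneracy at zero and infinite gradient. The new point is that the components of $f$ never get close to this degeneracy. At \emph{every} point, blow-ups of $f$ are conformal maps of Carnot groups, so they are smooth by \cite{CC}. Hence at some small scale each component is close to a \emph{nonconstant} linear function. Near such a function the equation linearizes to one covered by H\"ormander's theorem, and the closeness improves at all smaller scales. Quasisymmetry supplies the uniform continuity that this argument needs. We neither use nor prove any gradient estimate for general $Q$-harmonic functions.

Improvement of flatness is De Giorgi's method. Savin \cite{Sa} developed it for small perturbations of smooth solutions, and Capogna--Garofalo \cite{CG} proved partial regularity theorems in Carnot groups of step two. For the higher derivatives we adapt the telescoping argument of Wang \cite{Wa}.

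Theorem \ref{thm:intro} makes it possible to construct smooth conformal maps as limits of homeomorphisms. In this way we obtain the sub-Riemannian form of the Lichnerowicz conjecture for compact manifolds.

\begin{corollary}\label{cor:lich}
Let $M$ be a compact equiregular sub-Riemannian manifold of dimension at least $2$. Then either the group of conformal diffeomorphisms of $M$ is compact in the uniform topology, or $M$ is conformally diffeomorphic to the boundary sphere of a real, complex, quaternionic or octonionic hyperbolic space, with its standard structure.
\end{corollary}

The Riemannian case is due to Lelong-Ferrand \cite{Fe71} and Obata \cite{Ob}, the CR case to Schoen \cite{Sc}, and the case of rank one parabolic geometries to Frances \cite{Fr}. We follow Lelong-Ferrand's quasiconformal approach, which needs no curvature tensor or Cartan connection.

Section \ref{sec:prelim} fixes the notation and states the results we quote. Section \ref{sec:blowup} contains the blow-up lemmas. Theorem \ref{thm:intro} is proved in Section \ref{sec:main}, and Corollary \ref{cor:lich} and the counterexample are in Section \ref{sec:examples}.

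\section{Notation and definitions}\label{sec:prelim}

A \emph{sub-Riemannian manifold} is a connected smooth $n$-manifold $M$ with a smooth bracket generating subbundle $\Delta\subset TM$ of rank $m$, and a smooth inner product on $\Delta$. We denote the Carnot--Carath\'eodory distance by $d$. Let $\Delta^j$ be spanned by the brackets of length at most $j$ of sections of $\Delta$. The manifold is \emph{equiregular} if every $\Delta^j$ has constant rank.

A \emph{smooth measure} is a measure with smooth positive density in charts. Popp's measure is a canonical example; see \cite{ABB}. We write $\nabla$ for the horizontal gradient and $\dv$ for the divergence with respect to a given smooth measure. The space $W^{1,q}$ consists of the $L^q$ functions with $\nabla u\in L^q$, and $W_0^{1,q}$ is the closure of $C_c^\infty$ in it. By Friedrichs' lemma, a continuous function in $W^{1,q}_{\loc}$ can be locally approximated by smooth functions, both uniformly and in $W^{1,q}$.

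An embedding $f$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$. We use the elementary properties of such maps from \cite[Chapters 10--11]{He}.

Fix a point $p_0$ of an equiregular manifold $M$. Near $p_0$, choose an orthonormal frame $X_1,\dots,X_m$ of $\Delta$, and identify $\nabla u$ with $(X_1u,\dots,X_mu)$. Extend it to a frame $X_1,\dots,X_n$ of $TM$, with weights $w_1\le\dots\le w_n$, so that the $X_i$ with $w_i\le j$ span $\Delta^j$. Then $Q=\sum_i w_i$. For $x\in\R^n$ put
\[
x':=(x_1,\dots,x_m),\qquad \delta_t x:=(t^{w_1}x_1,\dots,t^{w_n}x_n),
\]
and let $U:=(-1,1)^n$ and $U_t:=\delta_t(U)$. The \emph{rescaled charts} are
\[
\Phi_{p,r}(x):=\exp\Big(\sum_{i=1}^n r^{w_i}x_iX_i\Big)(p),
\qquad\text{so that}\quad \Phi_{p,rt}=\Phi_{p,r}\circ\delta_t .
\]
Given a smooth measure $\mu$, we equip such a chart with
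\[
X_i^{p,r}:=r\,\Phi_{p,r}^*X_i\quad(i\le m),\qquad
\omega^{p,r}\,dx:=r^{-Q}\Phi_{p,r}^*\mu,\qquad
d^{p,r}:=r^{-1}\Phi_{p,r}^*d .
\]
In a rescaled chart, $\nabla$ and $\dv$ refer to these fields and this density. Note that the energy $\int|\nabla u|^Q$ is unchanged by the rescaling.

The next theorem collects the standard facts on nilpotent approximation; see \cite{NSW,Be,ABB}.

\begin{theorem}\label{thm:charts}
There is a compact neighborhood $K$ of $p_0$ such that the following holds for every $R\ge1$, all $p\in K$ and all sufficiently small $r$, depending on $R$.
\begin{enumerate}
\item $\Phi_{p,r}$ is a diffeomorphism on $U_R$, and $X_i^{p,r}$, $\omega^{p,r}$ extend smoothly in $(p,r,x)$ to $r=0$.
\item The fields $X_i^{p,0}$ are an orthonormal left-invariant horizontal frame of a Carnot group $G_p=(\R^n,d_p)$ with dilations $\delta_t$. The density $\omega^{p,0}$ is a positive constant, and for $i,j\le m$ we have $X_i^{p,0}(0)=\partial_i$, $X_i^{p,0}x_j=\delta_{ij}$ and $\dv X_i^{p,0}=0$.
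\item On $U_R\times U_R$ we have $d^{p,r}(x,y)\le C_R|x-y|^{1/w_n}$, and $d^{p,r}\to d_{\bar p}$ uniformly as $(p,r)\to(\bar p,0)$. Moreover, $B(p,r/C)\subset\Phi_{p,r}(U)\subset B(p,Cr)$.
\end{enumerate}
\end{theorem}

We need the estimates of H\"ormander \cite{Ho}, in the form proved by Kohn \cite{Ko}. Their constants are uniform in compact families of vector fields and densities; see \cite[Section 2.4]{St}.

\begin{theorem}\label{thm:hormander}
There are $r_0,\sigma>0$ such that the following holds in the chart $\Phi_{p,r}$, with constants independent of $p\in K$ and $0\le r\le r_0$.
\begin{enumerate}
\item For $\phi\in W_0^{1,2}(U)$, we have $\|\phi\|_{H^\sigma(\R^n)}\le C\|\nabla\phi\|_{L^2(U)}$, where $H^\sigma$ is the Euclidean Sobolev space.
\item Let the constant matrix $a$ range over a compact set of symmetric positive definite matrices. If $\psi$ is smooth and $h\in L^2(U)$ solves $-\dv(a\nabla h)=\psi$, then $h$ is smooth and
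\[
\|h\|_{C^k(U_{1/2})}\le C_k\big(\|h\|_{L^2(U)}+\|\psi\|_{C^{k+n}(U)}\big)\quad\text{for all }k.
\]
\end{enumerate}
\end{theorem}

The usual form of (1) has an extra term $\|\phi\|_{L^2}$ on the right. It is removed by integrating $\phi^2$ against $\dv(x_1X_1^{p,r})=1+O(r)$ and integrating by parts.

\begin{definition}\label{def:energy}
A locally quasisymmetric homeomorphism $f\colon M\to N$ \emph{preserves energy} if there are smooth measures $\mu$ and $\nu$ with the following property. A continuous function $v$ belongs to $W^{1,Q}_{\loc}(N)$ if and only if $v\circ f\in W^{1,Q}_{\loc}(M)$, and in that case
\begin{equation}\label{eq:energy}
\int_O|\nabla(v\circ f)|^Q\,d\mu=\int_{f(O)}|\nabla v|^Q\,d\nu
\quad\text{for all open }O\subset M.
\end{equation}
\end{definition}

\begin{remark}\label{rem:smooth}
It suffices to verify the inequality $\le$ in \eqref{eq:energy} for smooth $v$, for both $f$ and $f^{-1}$. Indeed, by approximation and lower semicontinuity, the inequality extends to continuous $v\in W^{1,Q}_{\loc}$. Applying it to $f^{-1}$ and $v\circ f$ then gives equality.
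\end{remark}

The metric hypotheses enter only through the following known result.

\begin{theorem}\label{thm:known}
A homeomorphism satisfying the assumptions of Theorem \ref{thm:intro} preserves energy with respect to the Popp measures.
\end{theorem}

This is assembled from the literature as follows. The manifolds are locally Ahlfors $Q$-regular and support a local $1$-Poincar\'e inequality \cite{NSW,Je}. So by \cite[Theorems 1.1 and 5.2]{BKR} and \cite[Theorem 9.8]{HKST}, the maps $f$ and $f^{-1}$ are locally quasisymmetric, belong to $N^{1,Q}_{\loc}$, and preserve null sets. By \cite{MM}, $f$ has an invertible differential between the tangent groups at almost every point. At such points $h_f=H_f$, so $H_f=1$ almost everywhere. For quasiconformal maps with this property, it is proved in \cite{CCLO} that almost everywhere the horizontal differential is a similarity, and the Jacobian with respect to the Popp measures is the $Q$th power of the similarity ratio. A change of variables gives \eqref{eq:energy} for smooth $v$, and likewise for $f^{-1}$.

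Finally, we quote three results on Carnot groups, due respectively to Pansu \cite{Pa}, Capogna--Cowling \cite{CC}, and Cowling--Ottazzi \cite{CO}.

\begin{theorem}\label{thm:carnot}
Let $G,G'$ be Carnot groups of dimension at least $2$.
\begin{enumerate}
\item A quasisymmetric homeomorphism $G\to G'$ is Pansu differentiable almost everywhere, and its differential is a graded isomorphism.
\item A quasiconformal self-map of $G$ whose Pansu differential is almost everywhere a similarity is smooth.
\item Suppose that some conformal diffeomorphism between domains in $G$ is not a composition of a left translation, a dilation and an isometric automorphism. Then $G$ is the Iwasawa group of a rank one symmetric space. In particular, $G$ is conformally diffeomorphic to the complement of a point in one of the spheres of Corollary \ref{cor:lich}.
\end{enumerate}
\end{theorem}

\emph{From now on, $M$ and $N$ are equiregular and have Hausdorff dimension $Q\ge2$, and we write $A(\xi):=|\xi|^{Q-2}\xi$.}

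\section{Blow-up lemmas}\label{sec:blowup}

We first show that energy preservation passes to limits.

\begin{lemma}\label{lem:limit}
Let $O,O'\subset\R^n$ carry equiregular horizontal frames $X,Y$ and smooth densities $\omega,\omega'$, which are limits in $C^\infty_{\loc}$ of frames $X^k,Y^k$ and densities $\omega_k,\omega_k'$. Let $f_k$ be embeddings, defined on open sets exhausting $O$, that preserve energy for the $k$th frames and densities. If $f_k$ converges locally uniformly to a locally quasisymmetric homeomorphism $F\colon O\to O'$, then $F$ preserves energy.
\end{lemma}

\begin{proof}
Let $v$ be smooth and let $O_1\Subset O$ be open. By \eqref{eq:energy}, $X^k(v\circ f_k)$ is bounded in $L^Q(O_1)$. Since $v\circ f_k\to v\circ F$ uniformly, it converges weakly to $X(v\circ F)$. Thus
\[
\int_{O_1}|X(v\circ F)|^Q\omega\,dx
\le\liminf_{k\to\infty}\int_{f_k(O_1)}|Y^kv|^Q\omega_k'\,dy
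\le\int_{F(\overline{O_1})}|Yv|^Q\omega'\,dy.
\]
Exhausting an arbitrary open set by such $O_1$ gives the inequality $\le$ in \eqref{eq:energy}. By degree theory, $f_k^{-1}\to F^{-1}$ locally uniformly in $O'$, so the same holds for $F^{-1}$. Now use Remark \ref{rem:smooth}.
\end{proof}

For the rest of this section, $f\colon M\to N$ preserves energy, $p_0\in M$, and $q:=f(p_0)$. We fix a smooth function $v$ near $q$ with $\nabla v\ne0$, and put $u:=v\circ f$. The next lemma is a version of the morphism property of \cite{CC,CCLO}.

\begin{lemma}\label{lem:equation}
Let $b:=-|\nabla v|^{-Q}\dv A(\nabla v)$, which is smooth near $q$. For every continuous $\phi\in W^{1,Q}$ supported near $p_0$,
\begin{equation}\label{eq:pde}
\int A(\nabla u)\cdot\nabla\phi\,d\mu=\int(b\circ f)\,|\nabla u|^Q\phi\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi:=\phi\circ f^{-1}$. Apply \eqref{eq:energy} to $v+t\psi$ and differentiate at $t=0$. The left side of \eqref{eq:pde} then equals
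\[
\int A(\nabla v)\cdot\nabla\psi\,d\nu=\int b\,\psi\,|\nabla v|^Q\,d\nu .
\]
By \eqref{eq:energy}, the measure $|\nabla v|^Q\nu$ is the image of $|\nabla u|^Q\mu$ under $f$.
\end{proof}

Define $D(p,r):=\diam f(\Phi_{p,r}(U))$.

\begin{lemma}\label{lem:osc}
There are $C>0$, $0<\gamma\le1$, and a compact neighborhood $V\subset K$ of $p_0$ such that for $p\in V$ and all small $r$:
\begin{enumerate}
\item $D(p,r)\le Cr^\gamma$;
\item the functions $u\circ\Phi_{p,r}/D(p,r)$ have a common modulus of continuity on $U$;
\item $C^{-1}D(p,r)\le\inf_{c\in\R}\|u\circ\Phi_{p,r}-c\|_{L^2(U)}\le C D(p,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f$ is $\eta$-quasisymmetric on a ball centered at $p_0$, hence H\"older continuous there. This gives (1). Write $D=D(p,r)$. By quasisymmetry and Theorem \ref{thm:charts}(3),
\[
d\big(f(\Phi_{p,r}(x)),f(\Phi_{p,r}(y))\big)\le C\eta\big(C|x-y|^{1/w_n}\big)D
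\quad\text{for }x,y\in U.
\]
Since $v$ is locally Lipschitz, we get (2) and the upper bound in (3).

Again by quasisymmetry, $f(\Phi_{p,r}(U))$ contains $B(f(p),D/C)$. Along the integral curve of $\nabla v/|\nabla v|$ starting at $f(p)$, the function $v$ increases at a rate bounded away from zero. So the oscillation of $u\circ\Phi_{p,r}/D$ on $U$ is bounded away from zero. Together with (2), this gives the lower bound in (3).
\end{proof}

The following lemma holds at every point $p_0$, not merely at almost every point.

\begin{lemma}\label{lem:flat}
For every $\eps>0$ there are arbitrarily small $r>0$ and vectors $\xi\in\R^m\setminus\{0\}$ such that
\[
\|u\circ\Phi_{p_0,r}-u(p_0)-r\,\xi\cdot x'\|_{L^2(U)}<\eps r|\xi| .
\]
\end{lemma}

\begin{proof}
Let $r_k\to0$ and $D_k:=D(p_0,r_k)$. Denote the rescaled charts of $N$ by $\Psi$, and set
\[
f_k:=\Psi_{q,D_k}^{-1}\circ f\circ\Phi_{p_0,r_k}.
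\]
By quasisymmetry and Theorem \ref{thm:charts}, on each bounded set these maps are eventually defined, uniformly bounded and equicontinuous. A subsequence converges locally uniformly to a map $F\colon G_{p_0}\to G_q$ with $F(0)=0$ and $\diam F(U)=1$. This map is a quasisymmetric embedding. It is proper, and open by invariance of domain, so it is onto. By Lemma \ref{lem:limit} it preserves energy for Haar measures.

Let $F'$ be the vector of first layer components of $F$. For $\zeta\ne0$, apply \eqref{eq:energy} to the function $y\mapsto\zeta\cdot y'$, whose horizontal gradient is $\zeta$. It follows that the measure $|\zeta|^{-Q}|\nabla(\zeta\cdot F')|^Q\,dx$ does not depend on $\zeta$. So the Pansu differential given by Theorem \ref{thm:carnot}(1) is almost everywhere a similarity. In particular $G_{p_0}$ and $G_q$ are isometrically isomorphic. By Theorem \ref{thm:carnot}(2), $F$ is smooth, and for the same reason so is $F^{-1}$.

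Now take $\zeta=\nabla v(q)\ne0$. Then
\[
D_k^{-1}\big(u\circ\Phi_{p_0,r_k}-u(p_0)\big)\to\hat u:=\zeta\cdot F'
\quad\text{uniformly on }U.
\]
By \eqref{eq:energy}, $|\nabla\hat u|^Q$ is a positive multiple of the absolute value of the Jacobian of the diffeomorphism $F$. Hence $\xi_0:=\nabla\hat u(0)\ne0$. Taylor's formula gives $\hat u\circ\delta_t=t\,\xi_0\cdot x'+O(t^2)$ on $U$. Choose $t$ small and then $k$ large. The claim holds with $r=tr_k$ and $\xi=D_k\xi_0/r_k$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We prove a version of Theorem \ref{thm:intro} that allows arbitrary smooth measures. This form is the one needed for the limit maps in Section \ref{sec:examples}.

\begin{theorem}\label{thm:main}
Every homeomorphism $f\colon M\to N$ that preserves energy is a conformal $C^\infty$ diffeomorphism.
\end{theorem}

\begin{proof}
Fix $p_0\in M$. The argument has three parts. In the first two, $u$, $V$ and $\gamma$ are as in Section \ref{sec:blowup}.

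\medskip
\textbf{Part 1. Improvement of flatness.}
We claim that there are $\eps_0,C_0>0$ and $0<\theta\le1/4$, with $\theta^\gamma\le1/4$, having the following property. Suppose that $p\in V$, $0<\eps\le\eps_0$, $r^\gamma\le\eps^2$, $\xi\ne0$, and
\begin{equation}\label{eq:flat}
\|u\circ\Phi_{p,r}-c-r\,\xi\cdot x'\|_{L^2(U)}\le\eps r|\xi| .
\end{equation}
Then
\begin{equation}\label{eq:gradflat}
\|(\nabla u)\circ\Phi_{p,r}-\xi\|_{L^2(U_{1/2})}\le C_0\eps|\xi|,
\end{equation}
and \eqref{eq:flat} holds with $(r,\eps,c,\xi)$ replaced by $(\theta r,\eps/2,\tilde c,\tilde\xi)$, where
\begin{equation}\label{eq:increments}
r^{-1}|\tilde c-c|+|\tilde\xi-\xi|\le C_0\eps|\xi| .
\end{equation}

We work in the chart $\Phi_{p,r}$, and put
\[
e:=\frac{\xi}{|\xi|},\qquad \ell:=e\cdot x',\qquad
w:=\frac{u\circ\Phi_{p,r}-c}{r|\xi|}-\ell .
\]
Thus $\|w\|_{L^2(U)}\le\eps$. If $\eps_0$ is small, then \eqref{eq:flat} and Lemma \ref{lem:osc}(3) show that $r|\xi|$ is comparable to $D(p,r)$. By Lemma \ref{lem:osc}(2), $w$ has a modulus of continuity independent of all the parameters. After decreasing $\eps_0$ we therefore have
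\begin{equation}\label{eq:sup}
|w|\le1\quad\text{on }U.
\end{equation}
By Lemma \ref{lem:osc}(1) we also have $r|\xi|\le Cr^\gamma\le C\eps^2$.

Rescaling \eqref{eq:pde} gives
\[
|\dv A(\nabla\ell+\nabla w)|\le Cr|\xi|\,|\nabla\ell+\nabla w|^Q
\]
in the weak sense. By Theorem \ref{thm:charts}, $\nabla\ell=e+O(r)$ and $\dv A(\nabla\ell)=O(r)$, and here $r\le\eps^2$. Hence for all continuous $\phi\in W^{1,Q}$ with compact support in $U$,
\begin{equation}\label{eq:difference}
\Big|\int\big(A(\nabla\ell+\nabla w)-A(\nabla\ell)\big)\cdot\nabla\phi\;\omega^{p,r}dx\Big|
\le C\eps^2\int(1+|\nabla w|^Q)|\phi|\,dx .
\end{equation}
For $1/2\le|y|\le2$ and all $z\in\R^m$ we have the elementary inequalities
\begin{align}
(A(y+z)-A(y))\cdot z&\ge C^{-1}(|z|^2+|z|^Q),\label{eq:A1}\\
|A(y+z)-A(y)|&\le C(|z|+|z|^{Q-1}),\label{eq:A2}\\
|A(y+z)-A(y)-A'(y)z|&\le C(|z|^2+|z|^Q).\label{eq:A3}
\end{align}

Take a cutoff $0\le\chi\le1$ in $C_c^\infty(U)$ with $\chi=1$ on $U_{1/2}$, and use $\phi=\chi^Qw$ in \eqref{eq:difference}. By \eqref{eq:A1} and \eqref{eq:A2},
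\begin{align*}
\int\chi^Q(|\nabla w|^2+|\nabla w|^Q)\,dx
&\le C\int\chi^{Q-1}|w|\,(|\nabla w|+|\nabla w|^{Q-1})\,dx\\
&\qquad+C\eps^2\int\chi^Q|w|\,(1+|\nabla w|^Q)\,dx .
\end{align*}
Apply Young's inequality to the first term on the right, and absorb the gradient terms using \eqref{eq:sup} and the smallness of $\eps$. Since $|w|^Q\le w^2$, we obtain
\begin{equation}\label{eq:cacc}
\int_{U_{1/2}}(|\nabla w|^2+|\nabla w|^Q)\,dx\le C\int_U w^2\,dx+C\eps^2\le C\eps^2 .
\end{equation}
This proves \eqref{eq:gradflat}.

Next we choose $\theta$. For a unit vector $e$, the matrix $A'(e)=I+(Q-2)\,e\otimes e$ has eigenvalues in $[1,Q-1]$. Let $p\in V$, and suppose that
\begin{equation}\label{eq:linear}
\dv(A'(e)\nabla h)=0\quad\text{in }U_{1/2}\subset G_p,\qquad\|h\|_{L^2(U_{1/2})}\le1 .
\end{equation}
By Theorem \ref{thm:hormander}(2), applied to $h\circ\delta_{1/2}$, the norm $\|h\|_{C^2(U_{1/4})}$ is bounded independently of $p,e,h$. On $U_\theta$ the coordinates in $x'$ are at most $\theta$ in absolute value, and the others are at most $\theta^2$. So with $\zeta:=\nabla h(0)$ and a uniform constant $C_1$,
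\begin{equation}\label{eq:taylor}
|h(0)|+|\zeta|\le C_1,\qquad
\|h\circ\delta_\theta-h(0)-\theta\,\zeta\cdot x'\|_{L^2(U)}\le C_1\theta^2 .
\end{equation}
Fix $\theta\le1/4$ with $C_1\theta\le1/8$ and $\theta^\gamma\le1/4$, and take $C_0\ge C_1$.

Suppose that no $\eps_0$ works. Then there are counterexamples, indexed by $k$, with $\eps_k\to0$ and hence $r_k\to0$. We may assume that $p_k\to p$ and $e_k\to e$. By \eqref{eq:cacc} and Theorem \ref{thm:hormander}(1), a subsequence of $w_k/\eps_k$ converges in $L^2_{\loc}(U_{1/2})$ to a function $h$. The horizontal gradients converge weakly in $L^2(U_{1/2})$ to the horizontal gradient of $h$ in $G_p$.

Divide \eqref{eq:difference} by $\eps_k$, with $\phi\in C_c^\infty(U_{1/2})$ fixed. By \eqref{eq:A3} and \eqref{eq:cacc},
\[
\Big|\int A'(\nabla\ell_k)\,\frac{\nabla w_k}{\eps_k}\cdot\nabla\phi\;\omega^{p_k,r_k}dx\Big|\le C(\phi)\,\eps_k .
\]
In the limit, $h$ satisfies \eqref{eq:linear}. By \eqref{eq:taylor}, for large $k$,
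\[
\big\|(w_k/\eps_k)\circ\delta_\theta-h(0)-\theta\,\zeta\cdot x'\big\|_{L^2(U)}\le\theta/4 .
\]
Put $\tilde c_k:=c_k+\eps_kr_k|\xi_k|h(0)$ and $\tilde\xi_k:=\xi_k+\eps_k|\xi_k|\zeta$. Then \eqref{eq:increments} holds, and $|\tilde\xi_k|\ge|\xi_k|/2$ for large $k$. Therefore
\[
\|u\circ\Phi_{p_k,\theta r_k}-\tilde c_k-\theta r_k\,\tilde\xi_k\cdot x'\|_{L^2(U)}
\le\tfrac14\eps_k\theta r_k|\xi_k|\le\tfrac12\eps_k\theta r_k|\tilde\xi_k| .
\]
This is a contradiction, and the claim is proved.

\medskip
\textbf{Part 2. The horizontal gradient is H\"older continuous and nonzero.}
Fix $\eps_1\le\eps_0$ with $C_0\eps_1\le1/4$. By Lemma \ref{lem:flat} there are $r_1,c_1,\xi_1$, with $r_1^\gamma\le\eps_1^2$, for which \eqref{eq:flat} holds strictly at $p_0$. By continuity it holds, with the same data, for all $p$ in a neighborhood of $p_0$.

Put $r_j:=\theta^{j-1}r_1$ and $\eps_j:=2^{1-j}\eps_1$. Since $\theta^\gamma\le1/4$, we have $r_j^\gamma\le\eps_j^2$ for all $j$, so Part 1 can be iterated. This gives $c_j(p)$ and $\xi_j(p)$ satisfying \eqref{eq:flat} at scale $r_j$ with error $\eps_j$.

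By \eqref{eq:increments}, $|\xi_1|/2\le|\xi_j(p)|\le2|\xi_1|$. The vectors $\xi_j(p)$ converge to some $\xi(p)$, and $c_j(p)\to u(p)$ by continuity of $u$. Moreover,
\[
r_j^{-1}|c_j(p)-u(p)|+|\xi_j(p)-\xi(p)|\le C\eps_j\le Cr_j^\alpha,
\qquad \alpha:=\frac{\log2}{\log(1/\theta)}\le\frac12 .
\]
From here on, constants may depend on $r_1$ and $\xi_1$, but not on $p$. Combining this with \eqref{eq:flat} and \eqref{eq:gradflat}, we get for all small $r$
\begin{equation}\label{eq:firstorder}
\|u\circ\Phi_{p,r}-u(p)-r\,\xi(p)\cdot x'\|_{L^2(U)}
+r\|(\nabla u)\circ\Phi_{p,r}-\xi(p)\|_{L^2(U)}\le Cr^{1+\alpha}.
\end{equation}
Lebesgue's differentiation theorem gives $\nabla u=\xi$ almost everywhere. If $r$ is a suitable fixed multiple of $d(p,\bar p)$, then $\Phi_{p,r}(U)\cap\Phi_{\bar p,r}(U)$ has measure comparable to $r^Q$. Applying \eqref{eq:firstorder} at both points yields
\begin{equation}\label{eq:holder}
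|\xi(p)-\xi(\bar p)|\le C\,d(p,\bar p)^\alpha,\qquad C^{-1}\le|\xi(p)|\le C .
\end{equation}

\medskip
\textbf{Part 3. Smoothness.}
Choose smooth coordinates $v_1,\dots,v_n$ near $q=f(p_0)$ with $\nabla v_i(q)\ne0$ for every $i$. This is possible because at least one coordinate function has nonzero horizontal gradient, and a multiple of it can be added to the others. We now write $u=(u_1,\dots,u_n)$, where $u_i:=v_i\circ f$. By Lemma \ref{lem:equation},
\begin{equation}\label{eq:system}
-\dv A(\nabla u_i)=b_i(u)\,|\nabla u_i|^Q
\end{equation}
with smooth functions $b_i$. By Part 2, there are a neighborhood $V_0$ of $p_0$ and an exponent $\alpha>0$ such that \eqref{eq:firstorder} and \eqref{eq:holder} hold for every $u_i$, at all points in a neighborhood of $\overline{V_0}$. Since $\nabla u$ is bounded, \eqref{eq:system} may be tested with functions in $W_0^{1,2}$.

For $p\in V_0$ we identify a neighborhood of $p$ with a neighborhood of $0\in\R^n$ by means of $\Phi_{p,1}$. Let $\|g\|_r$ be the root mean square of $g$ over $U_r$, and put
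\[
[g]_r:=\|g\|_r+r\|\nabla g\|_r .
\]
Note that $[g]_r\le C\|g\circ\delta_r\|_{C^1(U)}$ by Theorem \ref{thm:charts}(1). Consider the following statement.

\smallskip
\noindent $S(t)$: \emph{There are $C,r_*>0$ such that for every $p\in V_0$ there is an $\R^n$-valued polynomial $P$, of degree at most $t$ and with coefficients bounded by $C$, for which $[u-P]_r\le Cr^t$ whenever $0<r\le r_*$.}
\smallskip

By \eqref{eq:firstorder}, $S(1+\alpha)$ holds. We show that if $t>1$, then $S(t)$ implies $S(s)$ for every noninteger $s\in(t,t+\alpha]$.

Fix $p$ and $i$, and let $P$ be given by $S(t)$. Since $t>1$, we have $P(0)=u(p)$ and $\nabla P(0)=\nabla u(p)$. Decrease $r_*$, independently of $p$, so that on $U_{r_*}$ the values of $u$ and $P$ stay in a ball where $b_i$ is smooth, and $\nabla u_i$ and $\nabla P_i$ stay within $|\nabla u_i(p)|/2$ of $\nabla u_i(p)$. Put
\[
w:=u_i-P_i,\qquad a:=A'(\nabla u_i(p)).
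\]
The matrices $a$ lie in a compact set of positive definite matrices, by \eqref{eq:holder}. On $U_r$, both $\nabla u_i$ and $\nabla P_i$ are within $Cr^\alpha$ of $\nabla u_i(p)$. Therefore
\begin{align*}
A(\nabla u_i)&=A(\nabla P_i)+a\nabla w+E, & |E|&\le Cr^\alpha|\nabla w|,\\
b_i(u)|\nabla u_i|^Q&=b_i(P)|\nabla P_i|^Q+g, & |g|&\le C(|u-P|+|\nabla w|).
\end{align*}
Now \eqref{eq:system} and $S(t)$ give
\begin{equation}\label{eq:frozen}
-\dv(a\nabla w)=\psi+\dv E+g,\qquad\|E\|_r+r\|g\|_r\le Cr^{s-1}.
\end{equation}
Here $\psi:=\dv A(\nabla P_i)+b_i(P)|\nabla P_i|^Q$ is smooth on $U_{r_*}$, and each of its derivatives is bounded uniformly in $p$.

Let $\rho_j:=2^{-j}r_*$. By the Lax--Milgram lemma, there is $h_j\in w+W_0^{1,2}(U_{\rho_j})$ with $-\dv(a\nabla h_j)=\psi$. Test the difference of this equation and \eqref{eq:frozen} with $w-h_j$. Using Theorem \ref{thm:hormander}(1) at scale $\rho_j$, we obtain
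\begin{equation}\label{eq:replacement}
[w-h_j]_{\rho_j}\le C\rho_j^s .
\end{equation}
The function $z_j:=h_{j+1}-h_j$ satisfies $\dv(a\nabla z_j)=0$ in $U_{\rho_{j+1}}$, and $\|z_j\|_{\rho_{j+1}}\le C\rho_j^s$. Let $k$ be the integer with $k-1<s<k$. Theorem \ref{thm:hormander}(2) gives
\begin{equation}\label{eq:derivatives}
\|z_j\circ\delta_{\rho_{j+2}}\|_{C^{k}(U)}\le C\rho_j^s,\qquad\|h_0\|_{C^{k}(U_{\rho_1})}\le C .
\end{equation}

For a smooth function $z$, let $Tz$ be the sum of the terms of its Taylor series at $0$ of weighted degree at most $k-1$, where $x_l$ has degree $w_l$. The operator $T$ commutes with $\delta_r$. By Taylor's formula,
\[
\|(z-Tz)\circ\delta_\tau\|_{C^1(U)}\le C\tau^k\|z\|_{C^k(U)}\quad\text{for }0<\tau\le1 .
\]
So \eqref{eq:derivatives} implies
\begin{align*}
[h_0-Th_0]_r&\le Cr^k &&\text{for }r\le\rho_1,\\
[z_j-Tz_j]_r&\le C\rho_j^s(r/\rho_j)^k &&\text{for }r\le\rho_{j+2},\\
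[Tz_j]_r&\le C\rho_j^s(r/\rho_j)^{k-1} &&\text{for }\rho_{j+1}\le r\le r_* .
\end{align*}
The coefficients of $Tz_j$ are at most $C\rho_j^{s-k+1}$. Hence $R:=Th_0+\sum_{j\ge0}Tz_j$ is a polynomial of degree less than $s$, with coefficients bounded uniformly in $p$. For $r=\rho_{J+1}$, write
\[
w-R=(w-h_J)+(h_0-Th_0)+\sum_{j<J}(z_j-Tz_j)-\sum_{j\ge J}Tz_j\quad\text{on }U_r .
\]
By \eqref{eq:replacement} and the three estimates above,
\[
[w-R]_r\le Cr^s+Cr^k+Cr^k\sum_{j<J}\rho_j^{s-k}+Cr^{k-1}\sum_{j\ge J}\rho_j^{s-k+1}\le Cr^s .
\]
The same bound follows for intermediate radii. Replacing each $P_i$ by the corresponding $P_i+R$ proves $S(s)$.

Thus $S(t)$ holds for arbitrarily large $t$, with the same $V_0$. The box $U_r$ contains the Euclidean ball of radius $\rho=r^{w_n}$. So the mean of $|u-P|^2$ over this ball is at most $C\rho^{2t/w_n-n}$. The charts $\Phi_{p,1}$ and their inverses have derivatives bounded uniformly in $p$. Consequently, in a fixed chart and for every $k$, on each small Euclidean ball of radius $\rho$ centered in $V_0$, the function $u$ is within $C_k\rho^k$ of a polynomial of degree less than $k$, in root mean square. By Campanato's theorem \cite{Cam}, $u\in C^\infty(V_0)$.

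We have shown that $f$ is smooth. The same argument applies to $f^{-1}$, so $f$ is a diffeomorphism. Let $J>0$ be its Jacobian with respect to $\mu$ and $\nu$. By \eqref{eq:energy} and continuity,
\[
|\nabla(v\circ f)|(p)=J(p)^{1/Q}\,|\nabla v|(f(p))
\]
for every smooth $v$ and every $p$. A covector therefore annihilates $df(\Delta_p)$ exactly when it annihilates the horizontal space at $f(p)$, so these two spaces coincide. The same identity shows that the adjoint of $df|_{\Delta_p}$ is a similarity. Thus $f$ is conformal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Combine Theorems \ref{thm:known} and \ref{thm:main}.
\end{proof}

\section{Examples and applications}\label{sec:examples}

We first prove the statement on conformal groups.

\begin{proof}[Proof of Corollary \ref{cor:lich}]
Let $\Gamma$ be the group of conformal diffeomorphisms of $M$. Its elements preserve energy, and hence the $Q$-modulus of curve families, with respect to Popp's measure. The compact space $M$ is Ahlfors $Q$-regular, Loewner and linearly locally connected \cite{HK}. In such a space, two pairs of points have small cross-ratio precisely when they lie in continua joined by a curve family of small modulus, quantitatively; see \cite{HK} and \cite[Sections 2--3]{BK}. So $\Gamma$ is uniformly quasi-M\"obius: there is a homeomorphism $\eta$ of $[0,\infty)$ such that
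\begin{equation}\label{eq:qm}
\frac{d(fz_1,fz_2)\,d(fz_3,fz_4)}{d(fz_1,fz_3)\,d(fz_2,fz_4)}
\le\eta\left(\frac{d(z_1,z_2)\,d(z_3,z_4)}{d(z_1,z_3)\,d(z_2,z_4)}\right)
\end{equation}
for all $f\in\Gamma$ and all distinct $z_1,\dots,z_4$.

If $\Gamma$ is equicontinuous, then uniform limits of its elements are quasisymmetric homeomorphisms. They belong to $\Gamma$ by Lemma \ref{lem:limit} and Theorem \ref{thm:main}, so $\Gamma$ is compact. Otherwise, by the convergence property of uniformly quasi-M\"obius groups \cite{Tu}, there are $f_k\in\Gamma$ and $a,b\in M$ such that
\begin{equation}\label{eq:collapse}
f_k\to a\quad\text{locally uniformly in }M\setminus\{b\}.
\end{equation}

\medskip
\textbf{Step 1.} \emph{Whenever \eqref{eq:collapse} holds, there is a conformal diffeomorphism $F\colon M\setminus\{b\}\to G_a$.}

Fix distinct $x,y\in M\setminus\{b\}$ and a point $c\ne a$. Then
\[
b_k:=f_k^{-1}(c)\to b,\qquad p_k:=f_k(x)\to a,\qquad r_k:=d(f_k(x),f_k(y))\to0 .
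\]
Put $F_k:=\Phi_{p_k,r_k}^{-1}\circ f_k$, and use \eqref{eq:qm} with $z_4=b_k$. The ratio $d(f_kz_3,c)/d(f_kz_2,c)$ tends to $1$ locally uniformly in $M\setminus\{b\}$. So the maps $f_k$ are uniformly quasisymmetric on each compact subset of $M\setminus\{b\}$, for large $k$. By Theorem \ref{thm:charts}, a subsequence of $F_k$ converges locally uniformly to an embedding $F$ with $d_a(Fx,Fy)=1$ and
\[
\frac{d_a(Fz_1,Fz_2)}{d_a(Fz_1,Fz_3)}
\le\eta\left(\frac{d(z_1,z_2)\,d(z_3,b)}{d(z_1,z_3)\,d(z_2,b)}\right).
\]
In particular $F$ is locally quasisymmetric. Taking $z_1=x$ and $z_2=y$ shows that $F(z)\to\infty$ as $z\to b$. Thus $F$ is proper, and open by invariance of domain, so it is onto. By Lemma \ref{lem:limit} and Theorem \ref{thm:main}, it is a conformal diffeomorphism.

\medskip
\textbf{Step 2.} The maps $F^{-1}\circ\delta_k\circ F$ extend to homeomorphisms of $M$ fixing $b$. They are conformal away from one point, so they belong to $\Gamma$ by Theorem \ref{thm:intro}. As $k\to\infty$, they converge to $b$ locally uniformly outside $b':=F^{-1}(0)$. By Step 1 there is a conformal diffeomorphism $M\setminus\{b'\}\to G_b$.

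Transport a nontrivial left translation of $G_b$ to $M$. By Theorem \ref{thm:intro} again, we get $g\in\Gamma$ with $g(b)\ne b$. The conformal map $F\circ g\circ F^{-1}$ is defined on $G_a$ minus a point, and it is unbounded near that point. So it is not a composition of translations, dilations and isometric automorphisms. By Theorem \ref{thm:carnot}(3), $G_a$ is conformally diffeomorphic to the complement of a point in a rank one boundary sphere. Then $F$ extends to a homeomorphism of $M$ onto this sphere, conformal away from $b$. A last application of Theorem \ref{thm:intro} shows that the extension is a conformal diffeomorphism.
\end{proof}

We close by showing that Liouville's theorem can fail when the dimension varies from point to point, as it is allowed to do in \cite{LZ}.

\begin{example}\label{ex:singular}
On the plane, with $z=x+iy$, consider the vector fields
\[
X_1:=\partial_x,\qquad X_2:=(x^2+y^2)\,\partial_y-2xy\,\partial_x .
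\]
They are linearly independent except at the origin, and $[X_1,[X_1,X_2]]=2\partial_y$. Let $d$ be their Carnot--Carath\'eodory distance. The map
\[
W(z):=\tfrac13x^3+xy^2+iy
\]
is a homeomorphism of the plane, and a diffeomorphism away from the origin. Since $X_1W=|z|^2$ and $X_2W=i|z|^2$, the metric away from the origin is the Riemannian metric $|dW|^2/|z|^4$.

Let $\delta_r(x,y):=(rx,r^3y)$. As $r\to0$, the fields $r\delta_r^*X_1$ and $r\delta_r^*X_2$ converge to $\partial_x$ and $x^2\partial_y$. By \cite{Be}, the distance $\hat d$ of these limit fields satisfies
\begin{equation}\label{eq:tangent}
r^{-1}d(0,\delta_rz)\to\hat d(0,z)\quad\text{uniformly on compact sets.}
\end{equation}
For Lebesgue measure, the pointwise dimension of the space is thus $4$ at the origin and $2$ elsewhere.

Let $\varphi(w):=w+w^2$, which is injective on $\{|w|<1/2\}$. On $W^{-1}(\{|w|<1/2\})$ define
\[
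f:=W^{-1}\circ\varphi\circ W .
\]
Away from the origin, $f$ is a conformal diffeomorphism, so $H_f=H_{f^{-1}}=1$ there. To treat the origin, put $W_r:=r^{-3}W\circ\delta_r=\frac13x^3+r^4xy^2+iy$. Then
\[
\delta_r^{-1}\circ f\circ\delta_r=W_r^{-1}\circ(W_r+r^3W_r^2)\to\mathrm{id}
\]
locally uniformly as $r\to0$. Together with \eqref{eq:tangent}, this gives $d(0,f(z))/d(0,z)\to1$ as $z\to0$. Hence $H_f=H_{f^{-1}}=1$ at \emph{every} point.

On the other hand, $\varphi(iy)=-y^2+iy$. So $f(iy)=s+iy$, where $\frac13s^3+sy^2=-y^2$, and hence $s\sim-(3y^2)^{1/3}$ as $y\to0$. In particular $f$ is not differentiable at the origin. The similarity ratio of $df$ at $z=iy$ is
\[
|\varphi'(W(z))|\,\frac{|z|^2}{|f(z)|^2}=|1+2iy|\,\frac{y^2}{s^2+y^2}\to0\quad\text{as }y\to0 .
\]
Therefore $f^{-1}$ has linear dilatation identically $1$, but it is not Lipschitz with respect to $d$ in any neighborhood of the origin.
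\end{example}

\end{document}
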